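\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Anomalous conductivity: persistence of the square-root law under nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that disorder fixes the growth exponent of the bulk thermal conductivity of a cold anharmonic chain beyond the predicted onset of the nonlinear regime. For the Fermi-Pasta-Ulam $\beta$ chain with random springs, the Green-Kubo conductivity with cutoff time $\tau$ is of exact order $\tau^{1/2}$ up to $\tau=(\beta T)^{-2-\theta}$, with $\theta>0$, uniformly in the length $N\ge\tau$. In this range it is asymptotic to the conductivity of a harmonic chain with renormalized springs. A bulk crossover to a smaller exponent on the scale $T^{-2}$ is therefore excluded. At all later times the conductivity stays above a power of $1/T$ greater than one. The proof rests on a bound for three-phonon resonances and uses no noise, kinetic approximation or ergodic hypothesis.
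\end{abstract}

\maketitle

The thermal conductivity of nanotubes has been found to grow as a power of their length, $\K\propto N^\alpha$ \cite{Chang}. Impurities and anharmonic forces both limit the free path of phonons, and each mechanism is expected to produce its own value of $\alpha$. To interpret a measured exponent one has to know up to which scale the impurities remain in control.

For oscillator chains \cite{review} there are firm answers in the harmonic case. Modes with frequencies below $N^{-1/2}$ escape localization \cite{Matsuda}, and $\alpha=\pm1/2$ depending on the contacts \cite{harmonic}. The spreading of wave packets in related linear models has also been bounded rigorously \cite{polymer}. For the disordered Fermi-Pasta-Ulam (FPU) chain, simulations first suggested normal conduction at low temperature \cite{LZH}, and later a return to anomalous conduction in longer chains \cite{DS}. Ivanchenko and Flach \cite{IF} proposed a sequence of regimes on the basis of perturbative estimates and simulations. Once the contact resistance is overcome they find $\alpha\approx1/2$, followed by $\alpha\approx1/3$--$2/5$ beyond a stochasticity threshold $N_c\propto(\beta T)^{-2}$. Rigorous work on weakly anharmonic disordered chains has concentrated on upper bounds for pinned systems \cite{pinned}. For acoustic chains, growth exponents have been derived within kinetic theory for ordered springs \cite{LS}, or bounded by means of quadratic charges \cite{Prosen} under assumptions on dynamical correlations \cite{Doyon}. To our knowledge no exponent has been proved for a noiseless acoustic chain with both disorder and anharmonicity.

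In this Letter we prove the exponent $1/2$ for the bulk Green-Kubo conductivity of the chain of Ref.~\cite{IF}, with matching upper and lower bounds. We show that it survives past the scale $(\beta T)^{-2}$ by a power of $T$, so this scale is not a bulk crossover as $T\to0$. We also obtain a lower bound that holds for arbitrarily long times.

The model consists of $N$ unit masses with free ends and bond stretches $r_n=x_{n+1}-x_n$:
\begin{equation}
H=\sum_{n=1}^N\frac{p_n^2}{2}+\sum_{n=1}^{N-1}V_n(r_n),\qquad
V_n(r)=\frac{g_n}{2}r^2+\frac{\beta}{4}r^4 .
\end{equation}
The $g_n$ are independent and have a common bounded density supported in a compact subinterval of $(0,\infty)$. This includes the choice $g_n=1+D\kappa_n$ of Ref.~\cite{IF}, with $\kappa_n$ uniform in $[-1/2,1/2]$, for every $0<D<2$. We write $\langle\cdot\rangle$ for the Gibbs average and $\E$ for the disorder average. The conductivity with cutoff time $\tau=1/\lambda$ is
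\begin{equation}
\K(\tau)=\frac{1}{NT^2}\,\E\int_0^\infty e^{-\lambda t}\langle J(t)J(0)\rangle\,dt,\qquad
J=-\frac12\sum_n(p_n+p_{n+1})V_n'(r_n).
\label{GK}
\end{equation}
The customary choice $\tau\sim N$ defines the exponent $\alpha$ \cite{review}.

Rescaling $p$ and $r$ by $\sqrt T$ leaves $\K$ unchanged and replaces $(T,\beta)$ by $(1,\eps)$, where $\eps=\beta T$. We use these units from now on. Put $s_n=\langle r_n^2\rangle$, and let $\K^0$ be the conductivity (\ref{GK}) of the harmonic chain with the renormalized springs $1/s_n$ (compare Ref.~\cite{GLC}).

Our result is the following. Let $\theta=10^{-3}$. There are positive constants $c,C,\eps_0,\tau_0$, depending only on the law of $g_n$, such that for $0<\eps\le\eps_0$ and $\tau_0\le\tau\le N$
\begin{align}
\text{(i)}\quad& c\sqrt\tau\le\K(\tau)\le C\sqrt\tau
\quad\text{and}\quad
\Big|\frac{\K(\tau)}{\K^0(\tau)}-1\Big|\le C\eps^{\theta/10},
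\qquad\text{if }\tau\le\eps^{-2-\theta};
\label{main1}\\
\text{(ii)}\quad& \K(\tau)\ge c\min\big(\sqrt\tau,\ \eps^{-1-1/400}\big),
\qquad\text{with no further restriction on }\tau .
\label{main2}
\end{align}
One may thus set $\tau=N$, or send $N\to\infty$ first. We treat the harmonic chain, then its resonances, and then restore the anharmonic force. All constants, including those implied by $\lesssim$, $\gtrsim$ and $\asymp$, depend only on the law of $g_n$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert-Schmidt norm.

We begin with the renormalized harmonic chain. Since $\partial s_n/\partial g_n=-\frac12\mathrm{Var}(r_n^2)\le-c$, the $s_n$ are independent and identically distributed, with $s_n\asymp1$ and a density bounded uniformly in $\eps\in[0,1]$. In particular their variance is bounded below. Put $y_n=r_n/\sqrt{s_n}$ and $w=(p_1,y_1,\dots,y_{N-1},p_N)$. The equations of motion are
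\begin{equation}
\dot p_n=F_n-F_{n-1},\qquad s_n\dot F_n=p_{n+1}-p_n,\qquad
F_n=y_n/\sqrt{s_n},\quad F_0=F_N=0 .
\end{equation}
They read $\dot w=\sB w$ with $\sB$ antisymmetric and tridiagonal. Let $L_0$ be their generator. The Hermitian matrix $\sh=i\sB$ has eigenvalues $\omega_a$, with $|\omega_a|\le\omega_*-1$ for a constant $\omega_*$. Let $G(z)=(\sh-z)^{-1}$, and let $\Pi_k$ be the (real) projection onto the modes with $|\omega_a|\le k$. For $k\ge1/N$, $0<\eta\le k$ and every coordinate $j$,
\begin{equation}
(\Pi_k)_{jj}\lesssim k,\qquad
\sum_{|\omega_a|>k}\omega_a^{-2}\lesssim\frac Nk,\qquad
\int_{-k}^k\im G_{jj}(\omega+i\eta)\,d\omega\lesssim k .
\label{dos}
\end{equation}
Indeed, a unit vector $w=\Pi_kw$ has $|\sB w|\le k$, so the discrete gradients of $p$ and $F$ have norm $O(k)$. A sequence $f$ of length $N$ obeys $\max_n|f_n|^2\le|f|^2/N+2|f||\nabla f|$. Hence $|w_j|^2\lesssim k$, which is the first bound. The other two follow by summing over dyadic frequency intervals.

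To a symmetric matrix $A$ we associate the observable $q_A=\frac12(w\cdot Aw-\Tr A)$, so that $L_0q_A=q_{[A,\sB]}$. Let the diagonal matrix $X$ assign position $n$ to $p_n$ and $n+\frac12$ to $y_n$. The harmonic current is $q_\sJ$ with $\sJ=[X,\sB]$. The equation $(\lambda-L_0)q_\sU=q_\sJ$ is solved by $\sU=\int_0^\infty e^{-\lambda t}e^{-t\sB}\sJ e^{t\sB}dt$. In the mode basis this gives
\begin{equation}
|\sU_{ab}|^2=\frac{|\sJ_{ab}|^2}{\lambda^2+(\omega_a-\omega_b)^2},\qquad
\|\sU\|\lesssim\tau,\qquad
\K^0=\frac{\lambda}{2N}\E\|\sU\|_2^2 .
\label{U}
\end{equation}
We abbreviate $\sU_k=\Pi_k\sU\Pi_k$ and $\sJ_k=\Pi_k\sJ\Pi_k$.

The size of $\sU$ is determined by transfer matrices. With $p_n=iP_n$, the equation $\sh w=zw$ becomes $F_n=F_{n-1}+zP_n$, $P_{n+1}=P_n-zs_nF_n$. We call $(y_{n-1},p_n)$ the $n$th cell. The vectors $v_n=(P_n,F_{n-1})$ obey
\begin{equation}
v_{n+1}=\sM_nv_n,\qquad
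\sM_n=\begin{pmatrix}1&-zs_n\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\z&1\end{pmatrix}.
\label{rec}
\end{equation}
Let $z=\omega+i\eta$ with $|\omega|\le\omega_*$ and $0\le\eta\le1$. We claim that a product $\sM^{(j)}$ of $j$ consecutive matrices satisfies, for every unit vector $v$,
\begin{equation}
\E\|\sM^{(j)}(z)\|^2\lesssim e^{C(\omega^2+\eta)j},\qquad
\E\log|\sM^{(j)}(\omega)v|\ge c\,\omega^2j-C .
\label{tm}
\end{equation}
Taking real and imaginary parts shows that it suffices to consider real $v$.

For $0<|\omega|\le\omega_0$, with $\omega_0$ small, we use the phase method of Ref.~\cite{PF}. Let $\bar s=\E s_n$. The mean matrix at $z=\omega$ preserves the form $P^2+\bar sF^2+\omega\bar sPF$. In this norm it is a rotation by an angle $q$ with $|q|\asymp|\omega|$, and at complex $z$ its norm is $1+O(\eta)$. The matrix $\sM_n$ is the mean matrix followed by a shear of zero mean and size $O(|z|)$. Each step therefore multiplies $\E|v_n|^2$ by at most $1+C(\omega^2+\eta)$, which proves the first bound. For real $z$, let $\xi$ be the shear parameter in this norm, so that $\sigma^2=\E\xi^2\asymp\omega^2$. Let $\phi_n$ be the angle between the vector and the shear axis just before the $n$th shear. The conditional mean of the increment of $\log|v_n|$ is
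\[
\tfrac12\E\log(1+\xi\sin2\phi_n+\xi^2\sin^2\phi_n)
=\tfrac18\sigma^2(1-2\cos2\phi_n+\cos4\phi_n)+O(|\omega|^3).
\]
Since $\xi$ is centered, $\E e^{im\phi_{n+1}}=e^{imq}\E e^{im\phi_n}+O(\omega^2)$ for $m=2,4$. Summing gives $|\sum_{n\le j}\E e^{im\phi_n}|\lesssim1/|\omega|+j|\omega|$, and the second bound follows.

For $\omega_0\le|\omega|\le\omega_*$ the first bound is trivial. For the second we use Furstenberg's theorem \cite{BL}: if bounded i.i.d. matrices generate a noncompact subgroup of $SL(2,\mathbb R)$ with no invariant finite set of lines, then $j^{-1}\E\log|\sM^{(j)}v|$ has a positive limit, uniformly in unit $v$. Our group contains nontrivial shears along $(1,0)$, and $\sM_n$ moves that line, so the theorem applies. The quantity $\inf_v\E\log|\sM^{(j)}v|$ is superadditive in $j$ and continuous in $(\omega,\eps)$. Each parameter value thus has a neighborhood on which it exceeds $1$ for some fixed $j$. A finite cover and superadditivity complete the proof of (\ref{tm}).

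Localization follows from these bounds. Cut the chain into blocks of $\ell=\lceil C_0/\omega^2\rceil$ cells, the last one possibly shorter. Let $G_{[\mu\nu]}$ be the part of $G$ connecting blocks $\mu\ne\nu$. For suitable constants $C_0$ and $c_0$,
\begin{equation}
\E\|G_{[\mu\nu]}(\omega+i\eta)\|_2^2\lesssim\eta^{-2}e^{-c|\mu-\nu|},
\qquad 0<\eta\le c_0\omega^2,\quad|\omega|\le\omega_* .
\label{loc}
\end{equation}
To prove this, put $\gamma=\log|\sM^{(\ell)}(z)v|$. By telescoping and (\ref{tm}), $\sM^{(\ell)}(z)-\sM^{(\ell)}(\omega)$ has root mean square norm $O(\ell\eta)$. Also $\|\sM^{-1}\|=\|\sM\|$ for unimodular $2\times2$ matrices, so replacing $\omega$ by $z$ lowers $\E\gamma$ by at most $O(\ell\eta)$. Choosing $C_0$ large and then $c_0$ small gives $\E\gamma\ge1$ and $\E e^{2|\gamma|}\lesssim1$ for all unit $v$. Hence $\E e^{-t\gamma}\le1-t+Ct^2\le e^{-t/2}$ for a fixed small $t>0$.

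Let $\varphi$ be the solution of (\ref{rec}) with $v_1=(1,0)$, let $\varphi_\mu$ be its restriction to block $\mu$, and let $u_\mu$ be its vector in the first cell of that block. Independence gives $\E(|u_\mu|/|u_\nu|)^t\le e^{-t(\nu-\mu)/2}$ for $\mu\le\nu$. If $Y_\mu^2$ is the average squared norm of the partial products within a full block, then $\E Y_\mu^2\lesssim1$ and, by convexity,
\[
Y_\mu^{-1}\lesssim\frac{|\varphi_\mu|}{\sqrt\ell\,|u_\mu|}\lesssim Y_\mu .
\]
Above the diagonal each column of $G$ is proportional to $\varphi$. For $\mu<\nu$ the matrix $G_{[\mu\nu]}$ therefore has rank one. Comparing it with $G_{[\nu-1,\nu]}$ and using $\|G\|\le1/\eta$, we find
\[
\eta^2\|G_{[\mu\nu]}\|_2^2\le\min\big(1,|\varphi_\mu|^2/|\varphi_{\nu-1}|^2\big)
\le\big(|\varphi_\mu|/|\varphi_{\nu-1}|\big)^{t/2}.
\]
The Cauchy-Schwarz inequality and $|G_{ij}|=|G_{ji}|$ now give (\ref{loc}).

We can now measure the contributions of the extended and the localized modes. For a large constant $C_1$,
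\begin{align}
\E\|\sU_k\|_2^2&\gtrsim Nk\tau^2, && C_1\lambda\le k\le\sqrt\lambda,
\label{low}\\
\E\|(\Pi_{2k}-\Pi_k)\sU\|_2^2&\lesssim Nk^{-3}\log^2(k^2\tau), && k\ge C_1\sqrt\lambda .
\label{high}
\end{align}
These auxiliary bounds are in the spirit of those for random polymers \cite{polymer}. Both come from the following function, in which $G=G(z)$ and $z=\omega+i\lambda$:
\begin{equation}
S(\omega)=\lambda\|G^\dagger\sJ G\|_2^2
=\sum_{a,b}\frac{\lambda|\sJ_{ab}|^2}{|\omega_a-z|^2|\omega_b-z|^2}
=\lambda\sum_{i,j}(X_{ii}-X_{jj})^2|G_{ij}|^2 .
\label{S}
\end{equation}
The last form uses $G[X,\sh]G=[G,X]$.

For (\ref{low}), let $|\omega|\le k/2$ and choose $\asymp N\lambda$ disjoint segments of $\lfloor\tau\rfloor$ cells. On each segment solve (\ref{rec}) at the real frequency $\omega$, starting from $(1,i)$. Both shears conserve the flux $\im(\bar PF)=1$. Multiply the solution by a tent function $\chi$ of height $1$ and slope $O(\lambda)$ that vanishes on the two end cells, and call the result $\psi$. Then $|\psi^\dagger\sJ\psi|=\sum_j\chi_j\chi_{j+1}\gtrsim\tau$. The vector $f=(\sh-z)\psi$ is supported in the segment, and $\E|f|^2\lesssim\lambda$ by (\ref{tm}). Different segments give orthogonal vectors $f$, so the inequalities of Bessel and Jensen yield
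\[
\E S(\omega)\ge\lambda\sum_{\rm segments}\E\frac{|\psi^\dagger\sJ\psi|^2}{|f|^4}\gtrsim N\tau^2 .
\]
Integrate the mode sum in (\ref{S}) over $|\omega|\le k/2$. The integral of one term over the whole line is $2\pi|\sJ_{ab}|^2/[4\lambda^2+(\omega_a-\omega_b)^2]$, so the terms with $|\omega_a|,|\omega_b|\le k$ give at most $2\pi\|\sU_k\|_2^2$. The other terms give $O(N/k)$ by (\ref{dos}). This is small compared with $Nk\tau^2$ when $C_1$ is large, which proves (\ref{low}).

For (\ref{high}), observe that $|\sU_{ab}|^2$ is at most a constant times the integral of the corresponding term of (\ref{S}) over $|\omega-\omega_a|\le\lambda$. It is therefore enough to integrate $\E S$ over $k/2\le|\omega|\le\min(3k,\omega_*)$, where $\ell\asymp k^{-2}$. Use the last form in (\ref{S}) and put $d=C\log(k^2\tau)$ with $C$ large. Blocks at most $d$ apart contribute $\lesssim(\ell d)^2\Tr\im G$, whose integral is $\lesssim(\ell d)^2Nk$ by (\ref{dos}). By (\ref{loc}), the other blocks contribute $\lesssim N\ell\tau e^{-cd/2}\lesssim Nk^{-4}$ to $\E S$. This proves (\ref{high}).

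Combining (\ref{low}), dyadic sums of (\ref{high}) and the bound $\|\Pi_k\sU\|_2^2\lesssim Nk\tau^2$, we obtain
\begin{equation}
\K^0\asymp\sqrt\tau,\qquad
\E\|\sU\sB\|_2^2\lesssim N\sqrt\tau,\qquad
\E\|(\sU-\sU_k)\sB\|_2^2\lesssim\frac Nk\log^2(k^2\tau)\quad(k\ge C_1\sqrt\lambda).
\label{harm}
\end{equation}
For the last estimate we used $\|(\sU-\sU_k)\sB\|_2^2\le2\sum_{|\omega_a|>k}\omega_a^2\sum_b|\sU_{ab}|^2$.

The next step concerns resonances. The quartic potential couples a long wave to three other phonons. Since the long wave has almost zero frequency, it is damped efficiently only if those three are resonant among themselves. We show that this is rare. For a free harmonic chain of $l$ particles,
\begin{equation}
\mathrm{Prob}\big\{|\omega_1+\omega_2-\omega_3|\le l^{-13}
\text{ for some eigenfrequencies }\omega_1,\omega_2,\omega_3\ge1/l\big\}\lesssim1/l .
\label{nonres}
\end{equation}
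The case $\omega_1=\omega_2$ is included, and we may assume that $l$ is large. As in decorrelation estimates for the Anderson model \cite{Klopp}, we compare gradients of eigenvalues. The positive frequencies are simple. Their modes satisfy
\begin{equation}
F_{a,n+1}=(2-\omega_a^2s_n)F_{a,n}-F_{a,n-1},\qquad
F_{a,0}=F_{a,l}=0,\qquad\sum_ns_nF_{a,n}^2=1 .
\label{modes}
\end{equation}
For $\Omega=\omega_1+\omega_2-\omega_3$, first-order perturbation theory gives
\[
-2\,\partial\Omega/\partial s_n=\Gamma_n
:=\omega_1F_{1,n}^2+\omega_2F_{2,n}^2-\omega_3F_{3,n}^2 .
\]
A triple counted in (\ref{nonres}) is \emph{separated}, meaning that $\omega_3\ge\bar\omega+1/(2l)$, where $\bar\omega=\max(\omega_1,\omega_2)$.

We first show that, outside an event of probability $O(1/l)$, every separated triple has $\max_n|\Gamma_n|\ge l^{-8}$. Suppose that some triple violates this. Choose a site $n_0$ with $F_{3,n_0}^2\gtrsim1/l$, and put $m=74$. There are $2m$ further sites on one side of $n_0$, by symmetry on the right. The nine numbers $(\omega_a,F_{a,n_0-1},F_{a,n_0})$ lie in a fixed bounded set. Cover the part of this set where separation and $F_{3,n_0}^2\gtrsim1/l$ hold by a nonrandom $l^{-8}$-net of $O(l^{72})$ of its points. Running the recursion in (\ref{modes}) from the nearest net point produces sequences with
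\begin{equation}
|\Gamma_n|\le Cl^{-8},\qquad n_0\le n\le n_0+2m .
\label{flat}
\end{equation}

Now fix $n_0$ and a net point, and reveal $s_{n_0},s_{n_0+1},\dots$ in turn. Given the earlier springs, $\Gamma_{n+1}$ is a quadratic polynomial in $s_n$. Its leading coefficient is
\[
\omega_1^5F_{1,n}^2+\omega_2^5F_{2,n}^2-\omega_3^5F_{3,n}^2
\le\bar\omega^4\Gamma_n-(\omega_3^4-\bar\omega^4)\omega_3F_{3,n}^2
\le Cl^{-8}-c\,l^{-5}F_{3,n}^2 ,
\]
provided (\ref{flat}) has held so far. The recursion has a bounded inverse, so $F_{3,n}^2\gtrsim1/l$ on at least one of any two consecutive sites of the window. Whether $n$ is such a site is known before $s_n$ is revealed. At such a site the coefficient has modulus $\gtrsim l^{-6}$. The conditional probability that $|\Gamma_{n+1}|\le Cl^{-8}$ is then $\lesssim(l^{-8}/l^{-6})^{1/2}=1/l$. There are at least $m$ such sites, so (\ref{flat}) has probability $O(l^{-m})$. Summing over $n_0$ and the net gives $O(l^{1+72-74})=O(1/l)$, as asserted.

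It remains to treat triples with $|\Gamma_n|\ge l^{-8}$ for some $n$. Fix $n$ and all springs other than $s_n$. The mismatches $\Omega$ are eigenvalues of
\[
\sh^{(3)}=\sh\otimes1\otimes1+1\otimes\sh\otimes1+1\otimes1\otimes\sh .
\]
The determinant $\det(x-\sh^{(3)})$ is a polynomial of degree at most $(2l)^3$ in $s_n^{-1/2}$, and it vanishes identically for only finitely many $x$. For every other $x$, the equation $\Omega=x$ has at most $(2l)^3$ solutions $s_n$, counted over all triples. A change of variables gives
\[
\sum_{\rm triples}\int\mathbf 1\big(|\Omega|\le l^{-13}\big)
\Big|\frac{\partial\Omega}{\partial s_n}\Big|\,ds_n\lesssim l^{3-13}.
\]
A resonance with $|\Gamma_n|\ge l^{-8}$ thus has probability $O(l^{-2})$. Summing over $n$ proves (\ref{nonres}).

Localization transfers this estimate to chains of any length. Let $e_n$ be the unit vector of the coordinate $y_n$. The function $C_{nm}(t)=e_n\cdot e^{t\sB}e_m$ is even in $t$ and bounded by $1$. The weight of three-phonon resonances of width $\eta$ is the positive semidefinite matrix
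\begin{equation}
\Theta_{nm}=e_n^{\otimes3}\cdot\frac{\eta^2}{\eta^2+(\sh^{(3)})^2}\,e_m^{\otimes3}
=\eta\int_0^\infty e^{-\eta t}C_{nm}(t)^3\,dt .
\end{equation}
For small $\eta$, $N\ge1/\eta$ and every $n$, we claim that
\begin{equation}
\E\sum_m|\Theta_{nm}|\lesssim\eta^{1/168}.
\label{three}
\end{equation}

Consider the diagonal first. With $\rho(\omega)=\pi^{-1}\im\,e_n\cdot G(\omega+i\eta/3)e_n$ we have $\Theta_{nn}=\pi\eta\,(\rho*\rho*\rho)(0)$. Let primes refer to the free subchain formed by the particles within distance $\eta^{-1/14}$ of bond $n$. It has $l\asymp\eta^{-1/14}$ particles. Both $\rho$ and $\rho'$ are probability densities bounded by $1/\eta$, so $|\Theta_{nn}-\Theta'_{nn}|\lesssim\int|\rho-\rho'|$. The range $|\omega|\le l^{-1/3}$ contributes $O(l^{-1/3})$ by (\ref{dos}), and $|\omega|>\omega_*$ contributes $O(\eta)$. In between, the resolvent identity bounds $|\rho-\rho'|$ by $C/\eta$ times the entries of $G$ from $y_n$ to the cuts. By (\ref{loc}) the mean of this is $O(\eta^{-2}e^{-cl^{1/3}})$.

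In the subchain, triples containing a frequency of modulus below $1/l$ have spectral weight $O(1/l)$ by (\ref{dos}). Outside the event in (\ref{nonres}), all other triples have total frequency at least $l^{-13}$ in modulus. Hence
\[
\E\Theta_{nn}\lesssim l^{-1/3}+\eta^2l^{26}\lesssim\eta^{1/42}.
\]

Now let $R=\eta^{-1/56}$. Since $2|\Theta_{nm}|\le\Theta_{nn}+\Theta_{mm}$, the terms of (\ref{three}) with $|m-n|\le R$ give $O(R\eta^{1/42})$. By Plancherel's identity the other terms are bounded by
\[
\frac{\eta}{2\pi}\,\E\int\sum_{|m-n|>R}|e_m\cdot G(\omega+i\eta/2)e_n|^2\,d\omega\lesssim R^{-1/3}.
\]
Here we used $\frac\eta2G^\dagger G=\im G$ and (\ref{dos}) for $|\omega|\le R^{-1/3}$, the bound (\ref{loc}) for $R^{-1/3}<|\omega|\le\omega_*$, and the distance to the spectrum beyond $\omega_*$. Both contributions are $O(\eta^{1/168})$, which proves (\ref{three}).

We now restore the anharmonic force. The Gibbs measure is a product of even measures. Let $\pi_j$ be the monic orthogonal polynomials of the law of $y_n$, with the index $n$ suppressed; thus $\pi_1=y$ and $\pi_2=y^2-1$. Since $\langle r_nV_n'\rangle=1$, the force and the generator $L$ of the full dynamics decompose exactly as
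\begin{equation}
V_n'=F_n+\zeta_n,\qquad\zeta_n=\eps s_n^{3/2}\pi_3(y_n),\qquad
L=L_0-\sum_n\zeta_n(\partial_{p_{n+1}}-\partial_{p_n}).
\end{equation}
For observables we write $\|f\|^2=\langle f^2\rangle$, and $\|f\|_0$ for the corresponding norm in the standard Gaussian measure. The operator $L$ is skew-adjoint, with all polynomials in its domain. The current is $J=q_\sJ+J_1$, where $\|J_1\|^2\lesssim\eps^2N$ and $J_1$ is orthogonal to all quadratic polynomials.

The two measures are far apart when $N$ is large, but they can be compared on polynomials of bounded degree. Expand a polynomial in products of monic Hermite polynomials of the coordinates. Let $\cN$ be the linear map that replaces each $\mathrm{He}_j(y_n)$ by $\pi_j(y_n)$; it fixes every $q_A$. Uniformly in $N$, for $f$ of degree at most four,
\begin{equation}
\|\cN f\|=(1+O(\eps))\|f\|_0,\qquad
\|L\cN f-\cN L_0f\|\lesssim\eps\|f\|_0 .
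\label{compare}
\end{equation}
The first relation holds for any bounded degree. Both product bases are orthogonal, and each basis element has boundedly many nonconstant factors, whose norms change by $1+O(\eps)$.

For the second relation, split $L$ into the bond terms $(p_{n+1}-p_n)\partial_{r_n}-V_n'(\partial_{p_{n+1}}-\partial_{p_n})$, and split $L_0$ likewise. Then $\cN^{-1}L\cN-L_0=\sum_n\Delta_n$. Here $\Delta_n$ acts only on $(p_n,y_n,p_{n+1})$, as a finite matrix with entries $O(\eps)$. Every bond term annihilates constants and has a range of zero mean. Hence $\Delta_n=Q_n\Delta_nQ_n$, where $Q_n$ projects onto the Hermite products that depend on at least one of these three variables. On polynomials of degree $j$ we have $\sum_nQ_n\le2j$. So for any $f'$ of degree at most six, the Gaussian scalar product obeys
\[
\Big|\sum_n(f',\Delta_nf)_0\Big|\lesssim\eps\sum_n\|Q_nf'\|_0\|Q_nf\|_0\lesssim\eps\|f'\|_0\|f\|_0 .
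\]
This proves (\ref{compare}).

On quadratic observables the anharmonic force leaves the remainder
\begin{equation}
R_A:=(L_0-L)q_A=\sum_n\zeta_n\,(a_n\cdot w),\qquad a_n=-\sqrt{s_n}\,A\sB e_n .
\end{equation}
The three-term recursion $y\pi_3=\pi_4+O(1)\pi_2$ turns this into
\begin{equation}
R_A=\eps\cN Z+\eps\sum_nO(1)\,(a_n\cdot e_n)\pi_2(y_n),\qquad
Z=\sum_ns_n^{3/2}:\!y_n^3\,(a_n\cdot w)\!:\,,
\label{RA}
\end{equation}
where the colons denote the Gaussian Wick product. The polynomial $Z$ is the image of the tensor $\sum_ns_n^{3/2}e_n^{\otimes3}\otimes a_n$ under the Wick map. This map has norm $\sqrt{4!}$ and commutes with the harmonic evolution. The $e_n$ are orthonormal, so
\begin{equation}
\|Z\|_0^2\lesssim\sum_n|a_n|^2,\qquad\|R_A\|^2\lesssim\eps^2\|A\sB\|_2^2 .
\label{crude}
\end{equation}

For long waves most of this remainder is a time derivative. We remove it by a normal-form step, as is done for pinned chains \cite{pinned}. Fix $\eta=\eps^{0.84}$ and $\delta=\eps^{1+1/400}$. For $1/N\le k\le\eta$ there are polynomials $W$ and $R'$ such that
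\begin{equation}
R_{\sU_k}=LW+R',\qquad
\|W\|^2\lesssim Nk^3\tau^2,\qquad
\E\|R'\|^2\lesssim\delta^2Nk^3\tau^2 .
\label{nf}
\end{equation}
Indeed, for $A=\sU_k$ we have $a_n=\Pi_ka_n$. By (\ref{dos}) and (\ref{U}), $|a_n|^2\lesssim k^3\tau^2$ and $(a_n\cdot e_n)^2\lesssim k|a_n|^2$ in every realization. Let $\mathcal P$ project onto the eigenvalues of $L_0$ of modulus at most $\eta$. The fourth factor of the tensor has frequency at most $\eta$, so on the range of $\mathcal P$ the first three have total frequency at most $2\eta$. Since $\mathbf 1(|\Omega|\le2\eta)\le5\eta^2/(\eta^2+\Omega^2)$,
\[
\|\mathcal PZ\|_0^2\lesssim\sum_{n,m}(s_ns_m)^{3/2}\Theta_{nm}\,a_n\cdot a_m
\lesssim k^3\tau^2\sum_{n,m}|\Theta_{nm}| .
\]
The complement is $(1-\mathcal P)Z=L_0Y$, with $Y$ of degree four and $\|Y\|_0\le\|Z\|_0/\eta$. Put $W=\eps\cN Y$. Then $R'$ consists of $\eps\cN\mathcal PZ$, of $\eps(\cN L_0-L\cN)Y$, and of the $\pi_2$ sum in (\ref{RA}). By (\ref{three}) and (\ref{compare}),
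\[
\E\|R'\|^2\lesssim\eps^2Nk^3\tau^2\big(\eta^{1/168}+\eps^2/\eta^2+k\big).
\]
The bracket is $O(\eps^{1/200})$, which proves (\ref{nf}).

We are ready to prove statement (i). Define the norm $[f]$ by $[f]^2=\lambda\,\E\|(\lambda-L)^{-1}f\|^2$. Skew-adjointness of $L$ gives
\begin{equation}
[J]^2=N\K,\qquad[f]^2\le\tau\,\E\|f\|^2,\qquad[LW]^2\le\lambda\,\E\|W\|^2 .
\label{norm}
\end{equation}
We have $J=(\lambda-L)q_\sU+J_1-R_\sU$. The first term has squared norm $\lambda\E\|q_\sU\|^2=(1+O(\eps))N\K^0$. By the triangle inequality and (\ref{harm}), it suffices to show that
\[
\mathcal E:=\frac{[J_1-R_\sU]^2}{N\sqrt\tau}\lesssim\eps^{\theta/5}.
\]
Equations (\ref{harm}), (\ref{crude}) and (\ref{norm}) give $\mathcal E\lesssim\eps^2\tau$, which settles the range $\tau\le\eps^{-1.9}$. For $\eps^{-1.9}\le\tau\le\eps^{-2-\theta}$, take $k=\Lambda/\sqrt\tau$ with $\Lambda=\eps^{-1/800}$, so that $k\le\eta$. Apply (\ref{nf}) to $\sU_k$, and (\ref{harm}) and (\ref{crude}) to $\sU-\sU_k$. The result is
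\[
\mathcal E\lesssim\eps^2\sqrt\tau+\frac{\Lambda^3}{\tau}
+\eps^2\tau\Big(\eps^{1/200}\Lambda^3+\frac{\log^2\Lambda}{\Lambda}\Big)
\lesssim\eps^{1/4000}\log^2\frac1\eps\lesssim\eps^{\theta/5}.
\]
This proves (\ref{main1}).

Statement (ii) needs a separate argument, because $\K(\tau)$ need not be monotone. By (i) we may assume $\tau\ge\eps^{-2}$. We project the current onto an almost conserved observable, as in Refs.~\cite{Prosen,Doyon}. Choose $k=\min(\sqrt\lambda,\lambda/\delta)$, so that $C_1\lambda\le k\le\eps$, and let $\Phi=q_{\sU_k}+W$. By (\ref{dos}) and (\ref{nf}),
\[
(\lambda-L)\Phi=q_{\sJ_k}+R'+\lambda W,\qquad
\E\|(\lambda-L)\Phi\|^2\lesssim Nk\,(1+\delta^2k^2\tau^2+k^2)\lesssim Nk .
\]
The matrix $\sJ$ has zero diagonal and $\sJ_k=\lambda\sU_k-[\sU_k,\sB]$. Therefore $\langle Jq_{\sU_k}\rangle=\frac12\Tr(\sJ_k\sU_k)=\frac\lambda2\|\sU_k\|_2^2$ exactly, and its mean is $\gtrsim Nk\tau$ by (\ref{low}). The term $|\langle JW\rangle|\le\|J\|\|W\|\lesssim Nk^{3/2}\tau$ is negligible in comparison. Since $\|(\lambda+L)^{-1}J\|=\|(\lambda-L)^{-1}J\|$, the Cauchy-Schwarz inequality gives
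\[
Nk\tau\lesssim\E\langle J\Phi\rangle
=\E\big\langle\big((\lambda+L)^{-1}J\big)\,(\lambda-L)\Phi\big\rangle
\lesssim(N\K\tau)^{1/2}(Nk)^{1/2}.
\]
Thus $\K\gtrsim k\tau=\min(\sqrt\tau,1/\delta)$, which is (\ref{main2}).

These results can be compared with the earlier predictions. Statement (i) establishes, for the bulk coefficient, the exponent $1/2$ found in Ref.~\cite{IF}. It also excludes a crossover of this coefficient to any $\alpha<1/2$ at $\tau\propto(\beta T)^{-2}$. Such a crossover would make $\K/\sqrt\tau$ of order $\eps^{\theta(1/2-\alpha)}\to0$ at $\tau=\eps^{-2-\theta}$, contrary to (\ref{main1}). The scale $(\beta T)^{-2}$ does appear in the bound $\mathcal E\lesssim\eps^2\tau$, which treats the entire cubic force as resonant. By (\ref{three}), only a vanishing fraction of that force is resonant. Statement (ii) shows that if the bulk conductivity were finite at low temperature, as suggested for random masses in Ref.~\cite{LZH}, it would have to diverge faster than $1/T$. A plateau that decreases on cooling, such as the one of order $T^2$ or $T^4$ discussed in Ref.~\cite{IF}, cannot be the conductivity of the bulk.

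In conclusion, the square-root law of the disordered acoustic chain is stable against anharmonicity at fixed small energy density, up to times beyond $(\beta T)^{-2}$. The result concerns the Green-Kubo coefficient (\ref{GK}). We have not proved that it equals the steady-state conductivity between thermostats, which also involves the contacts. It is asymptotic in $T$, and so does not contradict the simulations of Ref.~\cite{IF} at moderate temperatures. The exponent $\theta$ has not been optimized. The true end of the square-root regime, if there is one, is not determined here, nor is the divergence of $\K$ as $\tau\to\infty$ at fixed $T$.

\begin{thebibliography}{99}
\bibitem{Chang} C.~W.~Chang {\it et al.}, Phys. Rev. Lett. {\bf 101}, 075903 (2008).
\bibitem{review} S.~Lepri, R.~Livi, and A.~Politi, Phys. Rep. {\bf 377}, 1 (2003); arXiv:2602.15512.
\bibitem{Matsuda} H.~Matsuda and K.~Ishii, Prog. Theor. Phys. Suppl. {\bf 45}, 56 (1970).
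\bibitem{harmonic} T.~Verheggen, Commun. Math. Phys. {\bf 68}, 69 (1979); O.~Ajanki and F.~Huveneers, Commun. Math. Phys. {\bf 301}, 841 (2011).
\bibitem{polymer} S.~Jitomirskaya, H.~Schulz-Baldes, and G.~Stolz, Commun. Math. Phys. {\bf 233}, 27 (2003); S.~Jitomirskaya and H.~Schulz-Baldes, Commun. Math. Phys. {\bf 273}, 601 (2007); L.~Li, W.~Wang, and S.~Zhang, arXiv:2601.08796.
\bibitem{LZH} B.~Li, H.~Zhao, and B.~Hu, Phys. Rev. Lett. {\bf 86}, 63 (2001).
\bibitem{DS} A.~Dhar and K.~Saito, Phys. Rev. E {\bf 78}, 061136 (2008).
\bibitem{IF} M.~V.~Ivanchenko and S.~Flach, arXiv:1009.3447.
\bibitem{pinned} C.~Bernardin and F.~Huveneers, arXiv:1111.6383; F.~Huveneers, arXiv:1203.3587; W.~De~Roeck, F.~Huveneers, and O.~A.~Pro\'sniak, arXiv:2308.11243.
\bibitem{LS} J.~Lukkarinen and H.~Spohn, Commun. Pure Appl. Math. {\bf 61}, 1753 (2008).
\bibitem{Prosen} T.~Prosen, Phys. Rev. E {\bf 89}, 012142 (2014).
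\bibitem{Doyon} B.~Doyon, arXiv:1912.01551.
\bibitem{GLC} B.~Gershgorin, Y.~V.~Lvov, and D.~Cai, Phys. Rev. Lett. {\bf 95}, 264302 (2005).
\bibitem{PF} L.~Pastur and A.~Figotin, {\it Spectra of Random and Almost-Periodic Operators} (Springer, Berlin, 1992).
\bibitem{BL} P.~Bougerol and J.~Lacroix, {\it Products of Random Matrices with Applications to Schr\"odinger Operators} (Birkh\"auser, Boston, 1985), Part~A, Chaps.~II and III.
\bibitem{Klopp} F.~Klopp, Commun. Math. Phys. {\bf 303}, 233 (2011).
\end{thebibliography}
\end{document}
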